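\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\O{\mathscr{O}}
\def\p{\mathfrak{p}}
\def\et{\textup{\'et}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\title[$K3$ surfaces with given zeta function]{$K3$ surfaces over finite fields with given zeta function and Picard lattice}
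\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the existence of a non-supersingular $K3$ surface over a given finite field with given zeta function, Picard lattice, and Frobenius action on that lattice. The characteristic is arbitrary and the field is not extended. Apart from the existence of an invariant Weyl chamber, the condition is local. It follows that the set of these zeta functions is computable. We make it explicit for Picard number $2$, and we show that, for a fixed algebraic part, almost every candidate occurs. We also show that lower bounds on special values cannot characterize these zeta functions.
\end{abstract}
\maketitle

\section{Introduction}
In this paper, we determine which zeta functions and which Picard lattices belong to non-supersingular $K3$ surfaces over a given finite field. The existence theorems of Taelman \cite{Ta1} and Ito \cite{Ito} prescribe the transcendental part of the zeta function after an unspecified extension of the base field. Here the field is fixed, and we prescribe the whole zeta function together with the Galois action on the Picard lattice.

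Throughout, $q=p^a$ is a prime power and $1\le m\le10$. Let $\nu_q$ be the valuation on $\overline{\Q}_p$ with $\nu_q(q)=1$. We consider polynomials
$$L(T)=\prod_{i=1}^{2m}(1-\gamma_iT)\in\Q[T]$$
of the following kind.

\begin{cond}\label{cond}\
\begin{itemize}
\item The $\gamma_i$ lie on the complex unit circle and have infinite order.
\item $L(T)\in\Z[1/p][T]$.
\item For some $1\le h\le m$, the valuations $\nu_q(\gamma_i)$ are $-1/h$, $0$, $1/h$, with multiplicities $h$, $2m-2h$, $h$.
\item $L=Q^e$ with $Q\in1+T\Q[T]$ irreducible, and the roots of $Q$ of negative valuation are conjugate over $\Q_p$.
\end{itemize}
\end{cond}

For a $K3$ surface $X$ over $\F_q$, write $\overline X=X\otimes\overline{\F}_q$. The zeta function of $X$ is equivalent to the polynomial
$$L(X/\F_q,T)=\det\bigl(1-T\Frob_q;\,H^2_{\et}(\overline X,\Q_\ell(1))\bigr),$$
where $\Frob_q$ is the geometric Frobenius. It is the product of an \emph{algebraic part}, whose roots are roots of unity, and a \emph{transcendental part} $L_{\rm trc}(X/\F_q,T)$, which has no such root. If $X$ is not supersingular, the latter satisfies Condition \ref{cond} \cite[Theorem 1]{Ta1}. We say that a polynomial \emph{occurs} if it equals $L(X/\F_q,T)$ for some $K3$ surface $X$ over $\F_q$.

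\begin{prob}[see \cite{EJ,KS}]\label{prob}
Which polynomials occur?
\end{prob}

A polynomial $P$ that occurs has $P(1)=0$. Elsenhans and Jahnel showed that $qP(-1)$ is a square, possibly zero; see \cite{EJ}, \cite[Theorem 2]{KS}, \cite[Theorem 1]{AS}. Auel and Shaikh \cite{AS} recently added lower bounds for the special values of $P$ at roots of unity. In the other direction, for $L$ as in Condition \ref{cond} and some $n\geq1$, the polynomial $\prod(1-\gamma_i^nT)$ is a transcendental part over $\F_{q^n}$. Taelman \cite{Ta1} proved this assuming semistable reduction. Ito \cite{Ito} proved it for $p\ge7$, and in most cases for $p=5$.

Note that $L=\prod(T-\gamma_i)$. For a prime number $\ell$, we put
$$L_\ell:=L\quad(\ell\ne p),\qquad L_p:=\prod_{\nu_q(\gamma_i)=0}(T-\gamma_i).$$
Let $N$ be an even lattice of signature $(1,21-2m)$ with an isometry $g$. A \emph{root} of $N$ is a vector of square $-2$. We say that $g$ \emph{preserves a Weyl chamber} if it fixes some $\xi\in N$ with $\xi^2>0$ which is orthogonal to no root. Equivalently, $N^g$ contains a vector of positive square and $(N^g)^\perp$ contains no root.

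\begin{cond}[Gluing at $\ell$]\label{glue}
There is an even unimodular $\Z_\ell$-lattice $H_\ell$, containing $N\otimes\Z_\ell$ as a primitive sublattice, with an isometry $g_\ell$ extending $g$, such that $g_\ell$ acts on $N^\perp\otimes\Q_\ell$ semisimply with characteristic polynomial $L_\ell$.
\end{cond}

Our main result is a local-global principle.

\begin{thm}\label{main}
Let $q$ be any prime power, and let $L$ satisfy Condition \ref{cond}. The following are equivalent.
\begin{enumerate}
\item There is a $K3$ surface $X$ over $\F_q$ with
$$L_{\rm trc}(X/\F_q,T)=L(T)\quad\text{and}\quad(\Pic(\overline X),\Frob_q)\simeq(N,g).$$
\item $g$ preserves a Weyl chamber, and Condition \ref{glue} holds for every $\ell$.
\end{enumerate}
Moreover, for any choice of the $(H_\ell,g_\ell)$ in $(2)$, one can find $X$ as in $(1)$ with $(H^2_{\et}(\overline X,\Z_\ell(1)),\Frob_q)\simeq(H_\ell,g_\ell)$ for all $\ell\ne p$.
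\end{thm}

\begin{cor}\label{algorithm}
There is an algorithm which decides, given $q$ and a polynomial whose roots are not all roots of unity, whether this polynomial occurs.
\end{cor}

We draw two explicit consequences. The first concerns geometric Picard number $2$, where the algebraic part is $(1-T)^2$ or $1-T^2$.

\begin{thm}\label{rank2}
Let $L$ satisfy Condition \ref{cond} with $m=10$.
\begin{enumerate}
\item $(1-T)^2L(T)$ occurs if and only if $qL(-1)$ is a square.
\item If $e$ is odd, $(1-T^2)L(T)$ occurs if and only if $qL(-1)\ne1$.
\end{enumerate}
\end{thm}

The integer $e$ divides both $a$ and $h$. Hence, in Picard number $2$, this solves Problem \ref{prob} for every non-square $q$, and for ordinary surfaces over every $\F_q$: the conditions of \cite{EJ} and \cite{AS} are sufficient. The second consequence concerns an arbitrary algebraic part.

\begin{thm}\label{density}
Let $C\in1+T\Z[T]$ have degree $22-2m$, with all roots being roots of unity and $C(1)=0$. Assume $m\ge2$ or $C(-1)=0$. Among the $L$ of degree $2m$ which satisfy Condition \ref{cond} and for which $qC(-1)L(-1)$ is a square, the proportion for which $CL$ occurs tends to $1$ as $q\to\infty$.
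\end{thm}

Behind this is an explicit criterion valid for each $q$, Theorem \ref{explicit}.

\begin{rem}
For ordinary $K3$ surfaces, Taelman \cite{Ta2} gave a classification by global lattices, whose existence half assumes semistable reduction. Brandhorst and Takada \cite{BrT} turned it into an enumeration by gluing. Theorem \ref{main} is unconditional and covers every finite height. It also contains the theorem of \cite{Ito}, with no restriction on $p$; see Remark \ref{recover}.
\end{rem}

\begin{rem}
One might hope that the square condition and lower bounds on special values answer Problem \ref{prob} in general, at least for large $q$. Proposition \ref{counter} disproves this. Outside Theorems \ref{rank2} and \ref{explicit}, our answer is the finite test of Corollary \ref{algorithm}, not a closed formula. We do not treat supersingular surfaces.
\end{rem}

As in \cite{Ta1,Ito}, we obtain $X$ by reducing a complex $K3$ surface with $CM$. We build this surface from the local data so that $g$ and $\gamma_1$ together come from a semilinear automorphism, and this gives descent to $\F_q$. The idea of descending by the Torelli theorem and the main theorem of complex multiplication comes from \cite{Ta2,Va}. The local-global method for isometries of unimodular lattices goes back to Gross--McMullen \cite{GM}, Bayer-Fluckiger--Taelman \cite{BT} and Bayer-Fluckiger \cite{Ba}.

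The paper is organized as follows. Section \ref{good} supplies the facts on reduction that we need. Section \ref{lattice} treats lattices with an isometry, and Section \ref{CM} constructs the surface with $CM$. Theorem \ref{main} is proved in Section \ref{proof}, and the explicit results in Section \ref{zeta}.

\section{Good reduction of $K3$ surfaces of finite height}\label{good}
The criteria of \cite{Ma,LM,BY} carry hypotheses on the degree, the residue characteristic, or semistable reduction, which we cannot arrange. We therefore prove the special case that we need. The principle that a non-uniruled component forces a smooth model is taken from \cite{KLSV}, and the purity argument from \cite{Es}. The following classical bound replaces the minimal model program.

\begin{lem}\label{degree}
Let $Z\subset\P^r$ be an integral surface over an algebraically closed field, not contained in a hyperplane and not birationally ruled. Then $\deg Z\ge2r-2$.
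\end{lem}
\begin{proof}
Let $S$ be a resolution of $Z$ and $M$ the pull-back of $\O(1)$. A multiple of $K_S$ is effective, so $K_S\cdot M\ge0$. The pull-back $\Gamma$ of a general hyperplane is an integral curve, and $h^0(M|_\Gamma)\ge r$. If $h^1(M|_\Gamma)=0$, then $h^0(M|_\Gamma)=(M^2-K_S\cdot M)/2$ by Riemann--Roch and adjunction. Otherwise Clifford's inequality, which holds on integral Gorenstein curves, gives $h^0(M|_\Gamma)\le M^2/2+1$.
\end{proof}

\begin{prop}\label{reduction}
Let $Y$ be a $K3$ surface over a finite extension $K$ of $\Q_p$, and let $\ell\ne p$. Assume that $H^2_{\et}(Y_{\overline K},\Q_\ell(1))$ is unramified, and that Frobenius has an eigenvalue $\alpha$ on it which is a Weil number of weight $0$ but not a root of unity. Then, after a finite extension of $K$, the surface $Y$ is the generic fiber of a smooth proper algebraic space over $\O_K$ whose special fiber is a $K3$ surface.
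\end{prop}
\begin{proof}
\emph{Step 1: a non-uniruled component.} By \cite[Theorem 1.1]{CP}, $Y$ has a regular proper flat model $\mathscr Y$. Let $\mathscr Y_s$ be its geometric special fiber, and $U\subset(\mathscr Y_s)_{\rm red}$ a smooth dense open subset. With coefficients in $\Q_\ell(1)$, we have an exact sequence
$$H^2(\mathscr Y_s)\to H^2(Y_{K^{\rm ur}})\to H^3_{\mathscr Y_s}(\mathscr Y_{\O_{K^{\rm ur}}}).$$
The middle term surjects onto $H^2(Y_{\overline K})$. By absolute purity \cite{Fu}, the last term injects into $H^1(U,\Q_\ell)$, which has weights $\ge1$. So $\alpha$ appears in $H^2(\mathscr Y_s)$.

On $H^2$ of a curve the eigenvalues are roots of unity, so $\alpha$ appears in $H^2_c(U)$. On $H^1$ of a proper curve the weights are $\le-1$, so $\alpha$ appears in $H^2$ of a smooth compactification of $U$. For a uniruled surface, $H^2$ is spanned by divisor classes. Hence some component of $\mathscr Y_s$ is not uniruled.

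\emph{Step 2: a projective model.} This component defines a discrete valuation $w$ of $K(Y)$. By Epp's theorem \cite{Ep}, after a finite extension of $K$ and an extension of $w$, a uniformizer $\pi$ of $K$ is a uniformizer for $w$. The residue field $\kappa$ of $w$ undergoes a finite extension, so it is still not uniruled. After an unramified extension, the residue field $k$ of $K$ is algebraically closed in $\kappa$.

Take a very ample line bundle $\mathscr L$ on $Y$, and use a nonzero section to regard $H^0(Y,\mathscr L^n)$ as a subspace of $K(Y)$. The elements with $w\ge0$ form an $\O_K$-lattice $\Gamma_n$, and $\Gamma_n/\pi\Gamma_n$ injects into $\kappa$. Every element of $\kappa$ is a quotient of two elements of $\Gamma_n/\pi\Gamma_n$ for large $n$. Fix $n$ such that these quotients generate $\kappa$.

Let $\mathscr Z$ be the closure of $Y$ in $\P(\Gamma_n)=\P^r_{\O_K}$. Its fibers have Hilbert polynomial $(r-1)t^2+2$. The center of $w$ is a geometrically integral surface $Z\subset\mathscr Z_k$ with function field $\kappa$, lying in no hyperplane. By Lemma \ref{degree}, $\deg Z\ge2r-2=\deg\mathscr Z_k$. So $Z$ is the only component of $\mathscr Z_k$, and it has multiplicity one. Replace $\mathscr Z$ by its normalization. Its special fiber then has no embedded points, so the geometric special fiber $Z'$ is integral and birational to $Z_{\overline k}$.

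\emph{Step 3: the singularities.} Let $Z^\nu$ be the normalization of $Z'$, let $S$ be the minimal resolution of $Z^\nu$, and let $M$ be the pull-back of $\O(1)$. The sheaf $\mathscr F=\O_{Z^\nu}/\O_{Z'}$ has Hilbert polynomial $-(K_S\cdot M)t/2+\text{const}$. As $K_S\cdot M\ge0$, we get $K_S\cdot M=0$, and $\mathscr F$ has finite length.

Write $K_S\sim_\Q\Delta\ge0$. Since $\Delta\cdot M=0$, the divisor $\Delta$ is exceptional over $Z^\nu$. By minimality, $\Delta^2=K_S\cdot\Delta\ge0$, so $\Delta=0$. Thus $K_S$ is torsion and $Z^\nu$ has only rational double points. Now
$$2+\operatorname{length}\mathscr F=\chi(\O_{Z^\nu})=\chi(\O_S).$$
By the classification of surfaces, $\chi(\O_S)\le2$, with equality only if $S$ is a $K3$ surface. So $Z'=Z^\nu$ is a $K3$ surface with rational double points. Artin's simultaneous resolution \cite{Ar} finishes the proof.
\end{proof}

For a $K3$ surface $X$ of finite height $h$ over a finite field, we put
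$$H_p(X):=H^2_{\rm cris}(\overline X/W(\overline\F_p))^{\varphi=p}.$$

\begin{lem}\label{crys}\
\begin{enumerate}
\item $H_p(X)$ is an even unimodular $\Z_p$-lattice of rank $22-2h$, in which $\Pic(\overline X)\otimes\Z_p$ is primitive. The Frobenius eigenvalues on it are those $\ell$-adic ones which are $p$-adic units.
\item Let $X$ be the special fiber of a smooth projective scheme over $\O_K$ with generic fiber $Y$. If the Galois module $H^2_{\et}(Y_{\overline K},\Z_p(1))$ has an unramified direct summand $H$ of rank $22-2h$, then $H\simeq H_p(X)$ as Galois modules.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By the slope decomposition \cite[II.7.2]{Il}, $H_p(X)\otimes W(\overline\F_p)$ is the slope $1$ part of $H^2_{\rm cris}$ and is an orthogonal direct summand. This gives unimodularity and the rank. The statement on eigenvalues follows from \cite{KM}. Primitivity holds because $\Pic(\overline X)/p$ injects into de Rham cohomology \cite{De2}.

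For evenness when $p=2$, lift $\overline X$ to characteristic $0$ \cite{De2}. By \cite[Theorems 1.8 and 14.5]{BMS}, there is a free $A_{\rm inf}$-module with a pairing whose base changes to $W(\C_p^\flat)$ and to $W(\overline\F_p)$ are the \'etale and the crystalline $H^2$. The \'etale pairing is even, and $A_{\rm inf}/2\to W(\C_p^\flat)/2$ is injective. So the pairing over $A_{\rm inf}$ is even, and hence so is the crystalline one.

(2) By \cite[Theorem 14.6]{BMS}, $H^2_{\rm cris}(X)$ is obtained from $H^2_{\et}(Y_{\overline K},\Z_p)$ by applying Kisin's functor and specializing to the Witt ring. This operation is additive and takes an unramified lattice to the associated unit-root crystal. So $H$ gives a direct summand of slope $1$, which by its rank is the whole slope $1$ part.
\end{proof}

\section{Lattices with an isometry and $CM$ fields}\label{lattice}
Put $\gamma=\gamma_1$ and $E=\Q(\gamma)$. This is a $CM$ field with $\gamma\overline\gamma=1$; let $E_0$ be its real subfield. There is a unique finite place $v$ with $\ord_v\gamma<0$, and $\gamma$ is a unit outside $v$ and $\overline v\neq v$. We have $[E_v:\Q_p]=h/e$. If $f$ is the residue degree of $v$, taking the norm of $\gamma$ gives $f\ord_v\gamma=-a/e$. In particular, $ef$ divides $a$.

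For each $\ell$, we can write
\begin{equation}\label{factor}
qL(T)=c\,L_\ell(T)\,D(T)\,T^{\deg D}D(T^{-1}),\qquad c\in\Z_\ell^\times.
\end{equation}
Here $D=1$ if $\ell\ne p$, and $D=\prod_{\nu_q(\gamma_i)>0}(T-\gamma_i)\equiv T^h\pmod p$ if $\ell=p$. Thus $qL\in\Z[T]$, and $qL$ and $L_\ell$ agree at each root of unity up to an $\ell$-adic unit. Also $L(\pm1)>0$.

If an isometry $t$ of a quadratic space $V$ has characteristic polynomial $P$ with $P(\pm1)\ne0$, then $t-t^{-1}$ is invertible and skew-adjoint. Hence
\begin{equation}\label{det}
\det V=P(1)P(-1)\quad\text{modulo squares.}
\end{equation}

\begin{lem}\label{disc}
Let $t$ be an isometry of a unimodular $\Z_\ell$-lattice $H$ with characteristic polynomial $P_1P_2$. Assume that the $P_i$ are coprime and that their sets of roots are stable under inversion. Put $H_i=\ker P_i(t)$. Then $H_1^\vee/H_1\simeq H/(H_1\oplus H_2)$, and this group is killed by $P_2(t)$.
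\end{lem}
\begin{proof}
The map $H\to H_1^\vee$ is surjective with kernel $H_2$, and $P_2(t)H\subset H_1$.
\end{proof}

The next lattice is a form of the classical hypergeometric one \cite{BH}.

\begin{lem}\label{cyclic}
Let $G\in\Z_\ell[T]$ be monic and squarefree, with $G(T)=T^{2d}G(T^{-1})$ and $G(\pm1)\ne0$. Put $P=(T^2-1)G$. Then $H(G):=\Z_\ell[T]/(P)$ carries a form which is a sum of hyperbolic planes, for which $T$ is an isometry, and which has the following properties.
\begin{enumerate}
\item The eigenvectors $u_\pm=(T\pm1)G$ satisfy $u_+^2=2G(1)$ and $u_-^2=(-1)^{d+1}2G(-1)$.
\item If $P=P_1P_2$ as in Lemma \ref{disc}, then $\ker P_1(T)$ has determinant $\Res(P_1,P_2)$ up to a unit.
\item If $G(-1)$ has even valuation, then $H(G)\otimes\Q_\ell$ contains an even unimodular lattice $H^+(G)$ preserved by the isometry which is $1$ on $u_-$ and $T$ on $u_-^\perp$. For odd $\ell$, it differs from $H(G)$ only in the summand on which $T+1$ is topologically nilpotent.
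\end{enumerate}
\end{lem}
\begin{proof}
Let $\mu(x)$ be the coefficient of $T^{d+1}$ in $x\in H(G)$, for the basis $T^{-d},\dots,T^{d+1}$. Since $T^{-d-1}P$ changes sign under $T\mapsto T^{-1}$, the functional $\mu$ is invariant under this involution. Put $(x,y)=\mu(x(T)y(T^{-1}))$. Then $(T^i,T^j)$ is $0$ for $|i-j|\le d$ and $1$ for $|i-j|=d+1$. So the Gram matrix has two zero diagonal blocks and unitriangular off-diagonal blocks, and the form is hyperbolic.

From $\mu(T^{-d}u_\pm)=1$ and $Tu_\pm=\pm u_\pm$, we get $(u_\pm,y)=(\pm1)^dy(\pm1)$. This gives (1). Part (2) follows from Lemma \ref{disc}, since $H/(H_1\oplus H_2)=\Z_\ell[T]/(P_1,P_2)$.

For (3), let $2j$ be the valuation of $G(-1)$, and put $u=\ell^{-j}u_-$. The lattice
$$H^+(G):=\Z_\ell u+\{x\in H(G):(x,u_-)\in\ell^j\Z_\ell\}$$
is even and $T$-stable, and it has the same covolume as $H(G)$. As $u^2\in2\Z_\ell^\times$, the reflection in $u$ preserves it. Compose this reflection with $T$.
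\end{proof}

We now pass from local lattices to a global one.

\begin{prop}\label{global}
Suppose that $(H_\ell,g_\ell)$ as in Condition \ref{glue} is given for every $\ell$. Then there exist a $CM$ field $F\supset E$ of degree $2m$, a quadratic space $V=(F,\Tr_{F/\Q}(\lambda x\overline y))$ of signature $(2,2m-2)$, and an even unimodular lattice $\Lambda\subset N_\Q\perp V$ with the following properties.
\begin{enumerate}
\item The place $v$ is totally ramified in $F$. We denote the place above it by $v$ again.
\item $\Lambda\cap N_\Q=N$, and $(\Lambda\otimes\Z_\ell,g\oplus\gamma)\simeq(H_\ell,g_\ell)$ for $\ell\ne p$.
\item $\Lambda\otimes\Z_p=H_p\perp(\Lambda_v\oplus\Lambda_{\overline v})$, where $\Lambda_v\subset F_v$ and $\Lambda_{\overline v}\subset F_{\overline v}$ are fractional ideals, and $g\oplus\gamma$ acts on $H_p$ as $g_p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V_\ell$ be the orthogonal complement of $N$ in $H_\ell\otimes\Q_\ell$. For $\ell=p$, add to it the hyperbolic space $E_v^e\oplus E_{\overline v}^e$. Then $V_\ell$ is the trace form of a Hermitian space of rank $e$ over $E\otimes\Q_\ell$, and $N_{\Q_\ell}\perp V_\ell$ contains an even unimodular lattice of rank $22$. By \eqref{det}, the negative rational number $\det(N)L(1)L(-1)$ has even valuation everywhere, so it is $-1$ modulo squares. An even unimodular $\Z_\ell$-lattice is determined by its rank and determinant. Hence $N_{\Q_\ell}\perp V_\ell\simeq\Lambda_{K3}\otimes\Q_\ell$ for all $\ell$, where $\Lambda_{K3}$ is the $K3$ lattice.

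For almost all $\ell$, the prime $\ell$ is odd and unramified in $E$, and $H_\ell$ is the orthogonal sum of $N\otimes\Z_\ell$ and a unimodular Hermitian $\O_E\otimes\Z_\ell$-lattice. Choose such a prime $\ell_0$ below a place $w_0$ of $E_0$ which is inert in $E$. By the classification of Hermitian forms \cite[Chapter 10]{Sch}, there is a Hermitian space $V$ over $E$ which agrees with the $V_\ell$ at all finite places except possibly $w_0$, has signature $(1,e-1)$ at one real place of $E_0$, and is negative definite at the others.

The quadratic spaces $N_\Q\perp V$ and $\Lambda_{K3}\otimes\Q$ have the same determinant and agree at all places other than $\ell_0$. By Hilbert reciprocity they agree at $\ell_0$ too, so $V\otimes\Q_{\ell_0}\simeq V_{\ell_0}$ as quadratic spaces. The two Hermitian spaces of rank $e$ at $w_0$ have trace forms with different Hasse invariants \cite[\S2]{Mi}. Therefore $V$ is also the prescribed Hermitian space at $w_0$.

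Since $v\ne\overline v$, a self-adjoint endomorphism of $V\otimes\Q_p$ may be prescribed arbitrarily on the $v$-component. By weak approximation, there is a self-adjoint $\beta\in\operatorname{End}_E(V)$ whose characteristic polynomial, which lies in $E_0[T]$, is Eisenstein at $v$ and has simple real roots at every real place. Then $F=E(\beta)$ is a $CM$ field satisfying (1). The space $V$ is a line over $F$, and adjunction induces complex conjugation on $F$. So $V$ has the stated form.

Finally, choose Hermitian isomorphisms $V\otimes\Q_\ell\simeq V_\ell$. By the uniqueness of unimodular Hermitian lattices at unramified places, we can do so in such a way that $H_\ell$ is the completion of one fixed lattice for almost all $\ell$. Choose a fractional ideal $\Lambda_v$, and let $\Lambda_{\overline v}$ be its dual. The local lattices in (2) and (3) then define $\Lambda$.
\end{proof}

\section{Construction of $K3$ surfaces with $CM$ and a lift of Frobenius}\label{CM}
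We use the main theorem of complex multiplication in the following form.

\begin{thm}[Rizov \cite{Ri}; see also \cite{Va}]\label{MT}
Let $Y$ be a complex projective $K3$ surface with $CM$ by $F$, where $F$ is embedded in $\C$ by its action on $H^{2,0}$. Then $Y$ is defined over $\overline\Q$. Let $\tau\in\Aut(\C/F)$, and let $s$ be a finite id\`ele of $F$ with Artin symbol $\tau|_{F^{\rm ab}}$. Then there is a Hodge isometry $\eta$ between the rational transcendental parts of $Y$ and $Y^\tau$ such that, on the transcendental part of \'etale cohomology with finite ad\`elic coefficients,
$$\tau^*=\eta\circ(s/\overline s)^{\varepsilon}.$$
The sign $\varepsilon=\pm1$ depends only on conventions.
\end{thm}

Assume from now on that (2) of Theorem \ref{main} holds. Let $\xi$ be a $g$-invariant vector of positive square orthogonal to no root, and let $F,V,\Lambda$ be as in Proposition \ref{global}.

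Embed $F$ in $\C$ so that $\lambda>0$, and declare the corresponding eigenline of $V_\C$ to be of type $(1,-1)$. This defines a Hodge structure of $K3$ type on $\Lambda\simeq\Lambda_{K3}$. Since $F$ acts transitively on $V\smallsetminus\{0\}$ by Hodge endomorphisms, the Hodge classes of $\Lambda$ are exactly $N$. By the surjectivity of the period map, $\Lambda=H^2(Y,\Z(1))$ for a projective $K3$ surface $Y$ with $CM$ by $F$ and $\Pic(Y)=N$. After changing the marking by the Weyl group and a sign, we may assume that $\xi$ is ample; see \cite[Chapters 7 and 8]{Hu}. We regard $Y$ as a surface over $\overline\Q$.

For $w\in\{v,\overline v\}$, choose an embedding $\overline\Q\subset\overline{F_w}$ inducing $w$. Let $\mathcal W$ be the group of $\tau\in\Gal(\overline{F_w}/F_w)$ which induce an integral power $\Frob_q^{j(\tau)}$ on the residue field. Since $f$ divides $a$, the map $j\colon\mathcal W\to\Z$ is surjective. For $\tau\in\mathcal W$, let $s\in F_w^\times$ be the element given by local class field theory, and put $u_\tau=(s/\overline s)^\varepsilon$.

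The id\`ele $u_\tau$ is $1$ outside $w,\overline w$. Its orders at $w$ and $\overline w$ are $\pm j(\tau)a/f$ and $\mp j(\tau)a/f$, with a sign that does not depend on the choice of $w$. In $F$ we have $\ord_v\gamma=-a/f=-\ord_{\overline v}\gamma$. So for one of the two choices of $w$, the id\`ele $u_\tau\gamma^{j(\tau)}$ is a unit at all finite places, for every $\tau$. We fix this $w$.

\begin{prop}\label{semilinear}
For every $\tau\in\mathcal W$, there is a $\tau$-semilinear automorphism $\iota_\tau$ of $(Y,\xi)$ which acts on $H^2_{\et}(Y,\widehat\Z(1))=\Lambda\otimes\widehat\Z$ as
$$\Phi_\tau:=g^{j(\tau)}\oplus u_\tau\gamma^{j(\tau)}.$$
\end{prop}
\begin{proof}
Put $j=j(\tau)$. The map $\Phi_\tau$ acts as $g_\ell^j$ on $H_\ell$ for every $\ell$, and by units on $\Lambda_v$ and $\Lambda_{\overline v}$. So it preserves $\Lambda\otimes\widehat\Z$.

By Theorem \ref{MT}, $\tau^*\Phi_\tau^{-1}$ equals $\eta\gamma^{-j}$ on $V$. On $N$ it equals $\tau^*g^{-j}$. Hence it is a rational Hodge isometry. It is integral at all primes, and it sends $\xi$ to the ample class $\tau^*\xi$. By the Torelli theorem, it is induced by an isomorphism $Y^\tau\to Y$. Let $\iota_\tau$ be the inverse of this isomorphism followed by the projection $Y^\tau\to Y$.
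\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Frobenius fixes an ample class, so $g$ preserves a Weyl chamber. Take $H_\ell=H^2_{\et}(\overline X,\Z_\ell(1))$ for $\ell\ne p$, and $H_p=H_p(X)$. These lattices are even and unimodular, and $N\otimes\Z_\ell$ is primitive in them. For $\ell\neq p$ this follows from lifting and the Kummer sequence, and for $\ell=p$ from Lemma \ref{crys}. The characteristic polynomial on $N^\perp$ is $L_\ell$ by the Tate conjecture \cite{MP,KMP,IIK}. Frobenius is semisimple on $\ell$-adic and crystalline cohomology by the Kuga--Satake construction \cite{De1,IIK}.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(1)$ and of the last assertion]
We keep the notation of Section \ref{CM}.

\emph{Reduction.} Choose a model of $Y$ and of its line bundles over a finite extension $K$ of $F_w$ whose residue field contains $\F_q$. For $\tau$ in the Weil group of $K$, the Galois action of $\tau$ differs from $\Phi_\tau$ by an element of the finite group $\Aut(Y,\xi)$. So the two actions agree on a closed subgroup of finite index, and after enlarging $K$ they agree everywhere. In particular, every $H_\ell$, including $H_p$, is an unramified Galois module on which Frobenius acts as a positive power of $g_\ell$.

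By Proposition \ref{reduction}, after enlarging $K$ again, $Y$ has a smooth proper model $\mathscr Y$. Let $X_0$ be its special fiber and $\overline X$ its geometric special fiber. The Frobenius eigenvalues show that $X_0$ has height $h$ and that $N\subset\Pic(\overline X)$ has finite index. So a multiple of an ample class lifts, and $\mathscr Y$ is a projective scheme.

\emph{The Picard lattice.} The index of $N$ in $\Pic(\overline X)$ is prime to every $\ell\ne p$, since $N\otimes\Z_\ell$ is primitive in $H_\ell$. By Lemma \ref{crys}, $H_p\simeq H_p(X_0)$ as Galois modules. In these two unimodular lattices, the sublattices on which Frobenius has finite order are $N\otimes\Z_p$ and $\Pic(\overline X)\otimes\Z_p$. By Lemma \ref{disc}, the valuations of their determinants depend only on the Galois module, so they are equal. Hence $N=\Pic(\overline X)$.

The class $\delta$ of a smooth rational curve on $\overline X$ is a root of $N$, so $\delta$ or $-\delta$ is effective on $Y$. Effective classes specialize to effective classes, so it is $\delta$. Therefore $\xi\cdot\delta>0$. It follows that $\xi$ is ample on $\overline X$, and hence on $\mathscr Y$.

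\emph{Descent.} Take $\tau\in\mathcal W$ with $j(\tau)=1$. An isomorphism between the generic fibers of smooth polarized families with non-ruled special fibers extends to the families \cite[Theorem 2]{MM}. So $\iota_\tau$ specializes to a $\Frob_q$-semilinear automorphism $\iota$ of $(\overline X,\xi)$. It acts as $g$ on $N$ and as $g_\ell$ on $H_\ell$ for $\ell\ne p$.

Lift $\iota$ to a semilinear bijection on the sections of a very ample multiple of $\xi$. By Lang's theorem, this space has a basis of fixed vectors. In the resulting coordinates, $\overline X$ is the base change of a surface $X$ over $\F_q$, and $\iota$ is the action of $\Frob_q$. This $X$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algorithm}]
Write the polynomial as $CL$, where $C$ is the algebraic part, and check Condition \ref{cond}. If $(N,g)$ satisfies (2) of Theorem \ref{main} and $\det(1-gT)=C$, then $|\det N|\le|\Res(C,qL)|$ by Lemma \ref{disc} and \eqref{factor}. This bounds the determinants of $N^g$ and of the definite lattice $(N^g)^\perp$. By reduction theory, we can list finitely many pairs $(N,g)$ covering all isomorphism classes, and test $(N^g)^\perp$ for roots.

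If $\ell$ is prime to $2\det N$ and to $qL(\pm1)$, Condition \ref{glue} holds automatically: add to $N\otimes\Z_\ell$ the sum of $e$ copies of $\{u_+,u_-\}^\perp\subset H(Q_\ell)$, where $Q_\ell^e=L_\ell$. For each of the remaining primes, the condition is a first-order statement about $\Z_\ell$, so it is decidable \cite{AK}.
\end{proof}

\begin{rem}\label{recover}
Theorem \ref{main} implies Taelman's conjecture \cite[Conjecture 1.2]{Ito} for every $p$. By \cite[\S\S3--4]{Ta1}, there is a $CM$ field $F\supset E$ of degree $2m$ with a form $V=(F,\Tr(\lambda x\overline y))$ of signature $(2,2m-2)$ which embeds in $\Lambda_{K3}\otimes\Q$. By Witt cancellation, we can choose an even unimodular lattice $\Lambda$ there such that $\Lambda\otimes\Z_p$ is the orthogonal sum of a hyperbolic lattice in the $v$- and $\overline v$-components and a complement $H_p$. For $n$ sufficiently divisible, $1\oplus\gamma^n$ preserves $H_p$ and all $\Lambda\otimes\Z_\ell$ with $\ell\ne p$. Now apply Theorem \ref{main} to $\prod(1-\gamma_i^nT)$ over $\F_{q^n}$, with $N=\Lambda\cap V^\perp$ and $g=1$.
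\end{rem}

\section{Construction of $K3$ surfaces with given zeta function}\label{zeta}
If $W$ is a free $\Z_\ell$-module with an automorphism, then $W\oplus W^\vee$ is a hyperbolic lattice with an isometry. In this way, the square of any product of cyclotomic polynomials and copies of $Q_\ell$ is the characteristic polynomial of a semisimple isometry of a hyperbolic lattice.

\begin{proof}[Proof of Theorem \ref{rank2}]
The condition in (1) is necessary by \cite{EJ}; see also \cite[Theorem 1]{AS}. In (2), the $(-1)$-eigenlattice of Frobenius is $\langle-2k\rangle$ with $k>1$. By Lemma \ref{disc}, $2k$ divides $2qL(-1)$, so $qL(-1)\neq1$.

We turn to sufficiency. If $e$ is even, (1) follows by taking the hyperbolic plane for $N$, $g=1$, and $W\oplus W^\vee$ for $N^\perp$. Let $e$ be odd. We realize the factor $Q_\ell^{e-1}$ on a summand $W\oplus W^\vee$, so that it remains to glue with $Q_\ell$. Put $A=q^{1/e}Q(1)$ and $B=q^{1/e}Q(-1)$. Then $B^e=qL(-1)$, and $\deg Q$ is divisible by $4$. Define $N=\Z x\oplus\Z gx$, with $g^2=1$, by
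$$(x+gx)^2=2A,\qquad(x-gx)^2=-2B.$$

Apply \eqref{factor} to $Q$ and $q^{1/e}$, and multiply the form on $H(Q_\ell)$ by the resulting unit $c$. The element $DQ_\ell$ generates $\ker(T^2-1)$ as a $\Z_\ell[T]$-module, and $(T\pm1)DQ_\ell=D(\pm1)u_\pm$. By Lemma \ref{cyclic}(1), these two vectors have squares $2A$ and $-2B$. So $\ker(T^2-1)\simeq N\otimes\Z_\ell$. Hence $N$ is an even lattice and Condition \ref{glue} holds for all $\ell$. If $B\ne1$, then $(N^g)^\perp=\langle-2B\rangle$ has no root, and Theorem \ref{main} gives (2).

If $B$ is a square, let $N'\subset N_\Q$ be the lattice with completions $H^+(Q_\ell)\cap N_{\Q_\ell}$. By Lemma \ref{cyclic}(3), the pair $(N',1)$ satisfies Condition \ref{glue} for all $\ell$. This gives (1).
\end{proof}

For a general algebraic part we must remove roots. We do this with Kneser's neighbor construction. Let $\Phi_k$ denote the $k$-th cyclotomic polynomial.

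\begin{lem}\label{minimum}
For every $\mu\ge1$ there is a constant $c(\mu)$ with the following property. Let $M$ be a definite lattice of rank at most $19$, with an isometry $g$ such that $\Phi_k(g)=0$, and assume $|\det M|>c(\mu)$. Then there is a $g$-stable lattice $M'\subset M_\Q$ which has no nonzero vector with $|x^2|\le\mu$ and satisfies $(M'\otimes\Z_\ell,g)\simeq(M\otimes\Z_\ell,g)$ for all $\ell$.
\end{lem}
\begin{proof}
Rank $1$ is clear. Suppose that the rank is $2$ and $k\le2$. We may assume that the content of the form is at most $\mu$. By Siegel's bound for class numbers and genus theory, the number of classes in the genus of $M$ tends to infinity with $|\det M|$. At most $\mu(2\mu+1)$ reduced forms of a given determinant have minimum at most $\mu$. This settles this case.

In the other cases, let $S$ be the set of nonzero $x\in M$ with $|x^2|\le\mu$. Its size is bounded in terms of $\mu$. Choose a prime $\ell\equiv1\pmod{2k}$ which is large in terms of $\mu$ and does not divide $\det M$. By the prime number theorem in progressions, we can take $\ell=O_\mu(\log|\det M|)$. Let $M_0$ be the saturation of the sublattice spanned by the vectors with $|x^2|\le\ell^2\mu$. It is $g$-stable. If $|\det M|$ is large, then $M_0\ne M$ by Hadamard's inequality.

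Fix a root $\omega\in\Z_\ell$ of $\Phi_k$. We claim that there is $y\in M\otimes\Z_\ell$ with
$$gy=\omega y,\qquad y^2=0,\qquad y\notin M_0\bmod\ell,\qquad(y,x)\in\Z_\ell^\times\ \ (x\in S).$$
Suppose $k\le2$, so that the rank is at least $3$. A proper subspace of $M/\ell M$ contains only a fraction $O(1/\ell)$ of the nonzero isotropic vectors, and Hensel's lemma gives $y$. Suppose $k\ge3$. The $\omega$-eigenspace is then totally isotropic, and it suffices to see that each of the last two conditions excludes a proper subspace of it modulo $\ell$. For $M_0$ this is clear. If $x\in S$ were orthogonal to the eigenspace modulo $\ell$, then $\ell$ would divide the determinant of $\Z[g]x$. This determinant is nonzero and at most $\mu^{19}$ in absolute value, so this is impossible for large $\ell$.

Choose an isotropic $y'\in M\otimes\Z_\ell$ with $gy'=\omega^{-1}y'$ and $(y,y')=1$. The isometry which sends $y\mapsto\ell^{-1}y$, $y'\mapsto\ell y'$ and fixes $\{y,y'\}^\perp$ commutes with $g$. Let $M'$ be obtained by applying it to $M$ at $\ell$. Then $\ell M'\subset M$ and $M'\cap S=\emptyset$. If $x\in M'\smallsetminus M$, then $\ell x$ is a unit multiple of $y$ modulo $\ell$. So $\ell x\notin M_0$, and $|x^2|>\mu$.
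\end{proof}

Let $C\in1+T\Z[T]$ have degree $22-2m$, with all roots being roots of unity and $C(1)=0$. Let $m_k$ be the multiplicity of $\Phi_k$ in $C$. Let $n$ be the least common multiple of $2$ and all $k$ with $m_k>0$. For a primitive $k$-th root of unity $\zeta_k$, put
$$\theta_k:=q\,\zeta_k^{-m}L(\zeta_k)\in\Z[\zeta_k+\zeta_k^{-1}].$$

\begin{thm}\label{explicit}
There is an absolute constant $c_0$ with the following property. Let $L$ be irreducible and satisfy Condition \ref{cond}. Assume the following for each $k$ with $m_k>0$.
\begin{itemize}
\item[(a)] Unless $k\le2$ and $m_k=1$, the number $\theta_k$ has odd valuation at some prime $\p_k\nmid n$ of $\Q(\zeta_k+\zeta_k^{-1})$, which is inert in $\Q(\zeta_k)$ if $k\ge3$.
\item[(b)] If $k\ge2$, the ideal obtained from $(\theta_k)$ by removing the primes dividing $n$, and also $\p_k$ if $k\ge3$, has norm greater than $c_0$.
\end{itemize}
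Then $CL$ occurs if and only if $qC(-1)L(-1)$ is a square.
\end{thm}
\begin{proof}
Necessity was recalled in the introduction. For the converse, put $r=m_1$ and $s=m_2$; these have the same parity. Put $C'=\prod_{k\ge3}\Phi_k^{m_k}$ and
$$A=qL(1)C'(1),\quad B=qL(-1)C'(-1),\quad\delta_1=(-1)^{r-1}2^rA,\quad\delta_2=(-1)^s2^sB.$$
If $s=0$, then $B$ is a square by assumption.

\emph{Step 1: local lattices.} For each $\ell$, we choose a squarefree divisor $\Psi$ of $C'$ over $\Z_\ell$, and an even unimodular lattice $H'$ with a semisimple isometry of characteristic polynomial $C'/\Psi$.
\begin{itemize}
\item If $\ell\mid n$, let $\Psi$ be the product of the $\Phi_k$ with $k\ge3$ and $m_k$ odd, and let $H'=W\oplus W^\vee$.
\item If $\ell\nmid n$, let $\Psi$ be the product of the $\Phi_k$ with $k\ge3$ and $m_k>0$. We allow ourselves to omit from $\Psi$ the irreducible factor corresponding to any $\p_k$ above $\ell$. Let $H'$ be a sum of \'etale algebras $\Z_\ell[T]/(\psi)$ with the forms $\Tr(x\overline y)$.
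\end{itemize}
If $s>0$, let $H_\ell$ be the orthogonal sum of $H(L_\ell\Psi)$, $H'$, and hyperbolic planes. On the planes we let $g_\ell$ act by $\pm1$, except that on one plane it swaps the two basis vectors if $r$ and $s$ are even. If $s=0$, use $H^+(L_\ell\Psi)$ instead, and let $g_\ell$ act trivially on the planes. Choose the numbers of planes so that the characteristic polynomial is $(T-1)^r(T+1)^sC'L_\ell$.

Let $V_{k,\ell}$ be the kernel of $\Phi_k(g_\ell)$ on $H_\ell\otimes\Q_\ell$. By Lemma \ref{cyclic}(1), $\det V_{k,\ell}=\delta_k$ up to squares and units for $k=1,2$. We can remove the units as follows. For odd $\ell$, rescale the form on the two summands of $H(L_\ell\Psi)$ on which $T-1$ and $T+1$ are topologically nilpotent. For $\ell=2$, the space $H_2\otimes\Q_2$ is hyperbolic, and it remains so if we rescale $H(L_2\Psi)$. So \eqref{factor} and \eqref{det} give
$$\det V_{1,2}\cdot\det V_{2,2}=-AB=\delta_1\delta_2$$
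modulo squares. This suffices if $s=0$. If $s>0$, rescale $H(L_2\Psi)$ so that $\det V_{1,2}=\delta_1$.

\emph{Step 2: a global lattice.} For $k\ge3$, the space $V_{k,\ell}$ is Hermitian over $\Q(\zeta_k)\otimes\Q_\ell$. Let $\p\nmid n$ be an inert prime. By Lemma \ref{cyclic}(2), the Hermitian determinant has valuation $\ord_\p\theta_k$ at $\p$ if the corresponding factor divides $\Psi$, and valuation $0$ otherwise. By (a), both local Hermitian spaces are therefore available at $\p_k$. So we can choose the polynomials $\Psi$ such that, for each $k\geq3$, the $V_{k,\ell}$ are the completions of a negative definite Hermitian space $V_k$.

Next let $k\le2$, $m_k\ge2$ and $\ell=\p_k$. Then $V_{k,\ell}$ is spanned by $u_\pm$, whose square has odd valuation, and by a unimodular summand of $H_\ell$ of positive rank. Multiply the form by a non-square unit on the summand of $H(L_\ell\Psi)$ containing $u_\pm$, and on one line of that unimodular summand. This changes the Hasse invariant of $V_{k,\ell}$. It changes neither its determinant nor the other $V_{j,\ell}$. By \cite[Chapter IV, Proposition 7]{Se}, we can thus arrange that the $V_{k,\ell}$ are the completions of a quadratic space $V_k$, of signature $(1,r-1)$ for $k=1$ and negative definite for $k=2$. If $k\leq2$ and $m_k=1$, we take $V_k=\langle\delta_k\rangle$.

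For almost all $\ell$, the lattice $H_\ell\cap\bigoplus_kV_{k,\ell}$ is the sum of unimodular lattices in the $V_{k,\ell}$. So, as in Proposition \ref{global}, these local lattices are the completions of a lattice $N\subset\bigoplus_kV_k$ with an isometry $g$. It satisfies Condition \ref{glue} for all $\ell$.

\emph{Step 3: removing roots.} Put $N_k=N\cap V_k$. By Lemma \ref{cyclic}(2) and (b), we have $|\det N_k|>c_0$ for $k\ge2$. The integer $n$ is absolutely bounded, so we may take $c_0\ge c(2n^2)$. Lemma \ref{minimum} gives local isometries of the $V_k$ commuting with $g$. Apply them to $N$. This does not affect Condition \ref{glue}, and afterwards no $N_k$ with $k\ge2$ has a nonzero vector with $|x^2|\le2n^2$.

A root in $(N^g)^\perp$ would have a nonzero component $x\in V_k$ for some $k\ge2$. Since $g^n=1$, we would have $nx\in N_k$ and $|(nx)^2|\le2n^2$, which is impossible. So $g$ preserves a Weyl chamber, and Theorem \ref{main} applies.
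\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Write $qL(T)=T^mR(T+T^{-1})$ with $R=qy^m+c_1y^{m-1}+\dots+c_m\in\Z[y]$. Then $\theta_k=R(\zeta_k+\zeta_k^{-1})$. We count the $R$ which have all roots in $(-2,2)$ and satisfy the square condition.

If $C(-1)=0$, the square condition is empty. Up to a boundary set, these $R$ are the integral points for which $R/q$ lies in a fixed bounded open semialgebraic set, and there are $\asymp q^m$ of them. If $C(-1)\ne0$, write $R=(y+2)R_1+(-1)^mb\,x^2$, where $b$ is the squarefree part of $C(-1)$ and $x\geq1$. Then $(x/\sqrt q,R_1/q)$ lies in a fixed set of the same kind, and there are $\asymp q^{m-1/2}$ points. In both cases, the points are equidistributed modulo any fixed integer.

The points for which $L$ vanishes at a root of unity have density $0$. So do those satisfying Condition \ref{cond} with $h\ge2$, since then $p^{\lceil a/2\rceil}$ divides $c_1$. A proportion at least $1/2-o(1)$ of the points have $p\nmid c_1$. If such an $L$ vanishes at no root of unity, it is irreducible by Kronecker's theorem, and it satisfies Condition \ref{cond} with $h=1$. It therefore suffices to show that (a) and (b) hold with density $1$.

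Fix $k$ with $m_k>0$. For each prime $\ell\equiv-1\pmod n$ with $\ell>c_0$, choose a prime $\p$ of $\Q(\zeta_k+\zeta_k^{-1})$ above $\ell$. It has degree one, and it is inert in $\Q(\zeta_k)$ if $k\ge3$. Vary the constant term of $R$ in the first case, and that of $R_1$ in the second. We see that the event $\ord_\p\theta_k=1$ has density $(\ell-1)/\ell^2$, independently for different $\ell$. The sum of these densities diverges. So at least two such events happen with density $1$. One of the two primes gives (a), and the other gives (b).
\end{proof}

Finally, we show that hypothesis (b) cannot be replaced by any lower bound for the norms of the $\theta_k$.

\begin{prop}\label{counter}
Let $C=(1-T^2)\Phi_{30}(T)$, and let $c>0$. For every sufficiently large $q$, there is an irreducible $L$ of degree $12$ satisfying Condition \ref{cond} and \emph{(a)}, such that the norms of $\theta_1,\theta_2,\theta_{30}$ exceed $c$ in absolute value, but $CL$ does not occur.
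\end{prop}
\begin{proof}
Put $\zeta=\zeta_{30}$ and $y_0=\zeta+\zeta^{-1}$, and let $\psi$ be the minimal polynomial of $y_0$. The ring $\Z[y_0]$ is a principal ideal domain. Choose $\rho\in\Z[y]$ of degree at most $3$ such that $\rho(y_0)$ generates a prime $\p\nmid30$ which has norm greater than $c$ and is inert in $\Q(\zeta)$. Put
$$R(y)=\psi(y)\bigl(qy^2+y-\lfloor q/2\rfloor\bigr)+\rho(y),\qquad L(T)=q^{-1}T^6R(T+T^{-1}).$$
As $q\to\infty$, we have $R/q\to\psi(y)(y^2-1/2)$. So for large $q$, the roots of $R$ lie in $(-2,2)$, the polynomial $L$ vanishes at no root of unity, and $\theta_1,\theta_2\asymp q$. The coefficient of $y^5$ in $R$ is $q+1$. Hence $L$ is irreducible and satisfies Condition \ref{cond} with $h=1$. Also $(\theta_{30})=\p$.

Suppose that $CL=L(X/\F_q,T)$. Let $M$ be the kernel of $\Phi_{30}(\Frob_q)$ on $\Pic(\overline X)$. It is even, negative definite of rank $8$, and has no roots. Since $\zeta^2-1$ is a unit, Lemma \ref{disc} shows that $\p$ kills $M^\vee/M$. Write $M=(I,\Tr(\lambda x\overline y))$, where $I$ is a fractional ideal of $\Q(\zeta)$ and $\lambda$ is totally negative. If $\mathfrak d$ is the different, then $\lambda I\overline I\mathfrak d$ is $(1)$ or $\p\Z[\zeta]$.

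In the first case, $M$ is unimodular. So $M\simeq-E_8$, which has roots. In the second case, compare $M$ with $-E_8$ and its Coxeter element, which give a pair $(I_0,\lambda_0)$ with $\lambda_0I_0\overline{I_0}\mathfrak d=(1)$. The element $\lambda/\lambda_0$ is totally positive, and $\p$ is the only inert prime at which it has odd valuation. The extension $\Q(\zeta)/\Q(y_0)$ is unramified at all finite places. So $\lambda/\lambda_0$ fails to be a local norm at exactly one place, which contradicts Hilbert reciprocity.
\end{proof}

\end{document}
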